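\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{dfn}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cc}{\mathbf{c}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title[Rank one asymptotically harmonic manifolds]{Rank one asymptotically harmonic manifolds are harmonic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A complete simply connected manifold without conjugate points is asymptotically harmonic if its horospheres share one constant mean curvature. We prove that every such manifold with rank one and Ricci curvature bounded below is harmonic: all its geodesic spheres have constant mean curvature. This holds in every dimension, and we assume no group action, no sign of the curvature and no convexity of horospheres. Hence the manifolds characterized by the equivalence theorem of Knieper and Peyerimhoff are exactly the harmonic manifolds of purely exponential volume growth.
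\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout, $X$ is a Riemannian manifold of dimension $n\ge2$ which is complete, simply connected and free of conjugate points. A unit vector $v\in SX$ determines a geodesic $c_v$ and a Busemann function $b_v$. Along $c_v$ we use the orthogonal Jacobi tensor $A_v$ with $A_v(0)=0$, $A_v'(0)=\id$, and the stable and unstable Jacobi tensors $S_v,U_v$, normalized to be $\id$ at $0$. We write $S(v)=S_v'(0)$, $U(v)=U_v'(0)$ and $D(v)=U(v)-S(v)\ge0$.

\begin{dfn}
$X$ is \emph{harmonic} if the volume density $\det A_v(r)$ does not depend on $v$. It is \emph{asymptotically harmonic} if $\tr U(v)$ equals a constant $h$. It has \emph{rank one} if $D(v)$ is invertible for some $v$.
\end{dfn}

The first condition concerns the mean curvature of spheres of every radius. The second, introduced by Ledrappier \cite{Le}, keeps only the limit of infinite radius. Harmonic manifolds are asymptotically harmonic, and the basic question about the weaker notion is whether the converse holds.

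The converse is known in dimension three for $h>0$ \cite{HKS,SS}. In higher dimensions it has been proved in the presence of large isometry groups. It holds for covers of closed negatively curved manifolds by \cite{FL,BFL,BCG}, and this was extended to other compact quotients by Zimmer \cite{Zi}. Heber \cite{He} proved it for homogeneous Einstein spaces. Without a group action, Castillon and Sambusetti \cite{CS} and Knieper and Peyerimhoff \cite{KP1,KP2} showed that many asymptotic properties of harmonic manifolds persist in negative curvature and in rank one, respectively. Our main result settles the question for the whole class studied in \cite{KP1,KP2}.

\begin{theorem}\label{thm:main}
Let $X$ be an asymptotically harmonic manifold of rank one whose Ricci curvature is bounded below. Then $X$ is harmonic.
\end{theorem}

The lower Ricci bound implies the bounds on $R$ and $\nabla R$ assumed in \cite{KP1} (Lemma \ref{lem:reg}). Combining Theorem \ref{thm:main} with \cite[Theorem 1.5]{KP1} and \cite{Kn}, we can add property (e) to the equivalences proved there.

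\begin{cor}
For an asymptotically harmonic manifold $X$ with Ricci curvature bounded below, each of the following implies the others.
\begin{itemize}
\item[(a)] The rank of $X$ is one.
\item[(b)] The geodesic flow is Anosov.
\item[(c)] $X$ is hyperbolic in the sense of Gromov.
\item[(d)] The volume growth is purely exponential of rate $h$.
\item[(e)] $X$ is a harmonic manifold of purely exponential volume growth.
\end{itemize}
In particular, these manifolds are Einstein. By \cite{He}, the homogeneous ones are real hyperbolic or Damek--Ricci spaces.
\end{cor}

We do not decide whether nonflat asymptotically harmonic manifolds of higher rank exist, nor whether the Ricci bound can be dropped.

The proof uses that the functions $e^{-sb_v}$ are eigenfunctions of $\Delta$ for all $s\in\C$. Section \ref{sec:green} relates their averages to the Green kernel at high energy. Section \ref{sec:exp} approximates these averages along a geodesic, to any exponential order, in terms of rational functions of $s$. The value of these rational functions at $s=\infty$ recovers the volume density. If they have no poles with $\Re s\ge h/2$, a Wronskian argument, modelled on one-dimensional inverse scattering, shows that they depend only on the distance (Section \ref{sec:proof}).

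The main difficulty lies in the poles with $\Re s=h/2$. They play the role of embedded eigenvalues, and we have no convexity with which to exclude those. We remove them in Section \ref{sec:indep} by constructing a local dilation on the boundary of a limit of $X$.

Several ideas come from earlier work. Lemma \ref{lem:regular} adapts the regularity argument in Wan's proof of the Lichnerowicz conjecture for closed manifolds \cite[Section 4]{Wa}; see also \cite{FL}. The divergence free field in Proposition \ref{prop:scat} is a multiple of the one used by Kim and Park \cite{KiPa}. Obtaining local symmetries from recurrence and algebraic groups goes back to \cite{Gr,BFL}. The finite dimensionality used in Section \ref{sec:proof} is that of Nikolayevsky \cite{Ni}.

\section{Asymptotically harmonic manifolds: general results}

\subsection{Bounded geometry}

\begin{lemma}\label{lem:reg}
An asymptotically harmonic manifold with Ricci curvature bounded below is real analytic, and so are its Busemann functions. Each $\nabla^kR$ and each $\nabla^{k+1}b_v$ is uniformly bounded.
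\end{lemma}

\begin{proof}
By \cite[Lemma 3.1]{KP1} and \cite{Es}, $U$ is continuous and each Busemann function $b$ is $C^2$ with $\nabla^2b=U(\nabla b)$. Thus $\Delta b=h$ and $b$ is smooth. The trace of the Riccati equation gives $\tr U(v)^2=-\mathrm{Ric}(v,v)$, so $\nabla^2b$ is bounded.

At a given point choose $n(n+1)/2$ Busemann functions $u_a$ whose gradients form a fixed configuration, such that the first $n$ are orthonormal and the $du_a\otimes du_a$ are linearly independent. Then $u_1,\dots,u_n$ form a chart of uniform size in which the metric is uniformly Lipschitz and
$$g^{ij}\partial_i\partial_ju_a+h\sum_i\partial_iu_a=h,\qquad g^{ij}\partial_iu_a\partial_ju_a=1 .$$
The second system expresses $g^{ij}$ rationally in the $du_a$. So a $C^{k,\vartheta}$ bound for the metric gives a $C^{k+2,\vartheta}$ bound for the $u_a$ by Schauder theory, and then a $C^{k+1,\vartheta}$ bound for the metric. This proves the bounds. The first system becomes an analytic quasilinear elliptic system, and its solutions are analytic \cite{Mo}.
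\end{proof}

If $n=2$, the curvature equals $-h^2$ and Theorem \ref{thm:main} is clear. From now on $n\ge3$ and $X$ satisfies the hypotheses of the theorem. By \cite[Theorems 1.3, 1.5 and Proposition 2.5]{KP1}, $h>0$, $\det D$ is constant, $D$ is uniformly positive, $X$ is Gromov hyperbolic, and for some $\alpha\in(0,1)$
\begin{equation}\label{eq:contr}
\|A_v(t')A_v(t)^{-1}\|\le Ce^{-\alpha(t-t')},\qquad \|S_v(t)\|\le Ce^{-\alpha t}\qquad(0\le t'\le t,\ t\ge1).
\end{equation}
The second fundamental forms of a sphere of radius $r$ and of the tangent horosphere differ by $(\int_0^r(S_v^*S_v)^{-1})^{-1}=O(e^{-2\alpha r})$ \cite[Lemma 2.3]{Kn}. Consequently, for $r=d(x,\cdot)$ we have uniformly
$$\Delta r-h=O(e^{-2\alpha r}),\qquad e^{-hr}\det A_v(r)\to1/\det D .$$
We put $C_0=\lim e^{-hr}\vol S_r(x)$.

Every sequence $(X,x_j)$ has a subsequence converging smoothly in the pointed sense. Since the estimates above are uniform, the limit again satisfies the hypotheses of Theorem \ref{thm:main}. Busemann functions converge to Busemann functions. Indeed, a limit function solves $\Delta b=h$ and touches a Busemann function from below, so the maximum principle applies.

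We call a tensor on $\{r\ge1\}$ \emph{small} if it and each of its derivatives decay exponentially in $r$, uniformly in the centre $x$.

\begin{lemma}\label{lem:transport}
All derivatives of $r$ are uniformly bounded on $\{r\ge1\}$, and $\Delta r-h$ is small. If $\partial_rf$ is small and $f$ is bounded with all derivatives near $\{r=1\}$, then $f$ is bounded and $df$ is small.
\end{lemma}

\begin{proof}
Let $T=\nabla^kr$ with $k\ge3$. Differentiating $|\nabla r|^2=1$ expresses the contractions of $T$ with $\nabla r$, and the Lie derivative of $T$ along $\nabla r$, through curvature terms and lower derivatives of $r$. By induction they are bounded. Now evaluate $T$ on Jacobi fields $A_v(t)w_i$, integrate in $t$, and use \eqref{eq:contr}. This bounds $T$. Interpolation then shows that $\Delta r-h$ is small. The same induction for $T=\nabla^kf$, $k\ge1$, has exponentially decaying inhomogeneous terms and proves the last claim.
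\end{proof}

\subsection{The boundary at infinity}

Fix $o\in X$. We use two results of \cite{KP2}. First, the points $\xi$ of the Gromov boundary $\partial X$ correspond to the Busemann functions $b_\xi$ with $b_\xi(o)=0$, and $\xi\mapsto\nabla b_\xi(x)$ is a homeomorphism onto $S_xX$. Second, the probability measures $\mu_x$ on $\partial X$ induced by the round measures satisfy
\begin{equation}\label{eq:conf}
d\mu_x(\xi)=e^{-hb_\xi(x)}d\mu(\xi),\qquad\mu=\mu_o .
\end{equation}

We write $(\cdot|\cdot)_x$ for the Gromov product and omit $x$ if $x=o$. Thus $2(y|\eta)=d(o,y)-b_\eta(y)$. By \eqref{eq:contr}, two geodesics from $x$ that are a bounded distance apart at time $T$ make an angle $O(e^{-\alpha T})$. Hence
\begin{equation}\label{eq:angle}
|\nabla b_\xi(x)-\nabla b_\eta(x)|\le Ce^{-\alpha(\xi|\eta)_x},
\end{equation}
and the same holds with a distance function in place of $b_\xi$. Integrating $\nabla(d(o,\cdot)-b_\eta)$ along the geodesic from $y$ to $y'$ gives
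\begin{equation}\label{eq:holder}
|(y|\eta)-(y'|\eta)|\le C_Ke^{-\alpha(y|y')}\qquad\text{if }(y|\eta),(y'|\eta)\le K .
\end{equation}
So the Gromov product extends continuously to the boundary. For $\xi\ne\eta$ put
$$m(\xi,\eta)=2(\xi|\eta)=-\min(b_\xi+b_\eta),\qquad m_x(\xi,\eta)=m(\xi,\eta)+b_\xi(x)+b_\eta(x).$$
The minimum is attained on the geodesic from $\eta$ to $\xi$. Applying \eqref{eq:conf} at the point at distance $T$ on the ray from $o$ to $\eta$, we get
\begin{equation}\label{eq:shadow}
\mu\{\xi:(\xi|\eta)\ge T\}\le Ce^{-hT}.
\end{equation}
It follows that, for $a\ge h/2$ and $d(o,x)=r$,
\begin{equation}\label{eq:sphere}
\int_{S_r(o)}e^{-ab_\eta}\le C_a(1+r)e^{ar},\qquad\int e^{-hb_\xi(x)/2}d\mu(\xi)\le C(1+r)e^{-hr/2}.
\end{equation}
All constants are independent of $o$.

\subsection{Regular boundary points}

We call $\xi$ \emph{regular} if $U$ is analytic near $\nabla b_\xi(x)\in SX$ for some $x$.

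\begin{lemma}\label{lem:regular}
The regular points form an open set of full measure. It carries an analytic structure for which $b_\xi(x)$ is jointly analytic, for all $x\in X$, and each map $\xi\mapsto\nabla b_\xi(x)$ is a local diffeomorphism. For regular $\xi$ and each multi-index $I\ne0$, the function $\partial_\xi^Ib_\xi$ is harmonic and grows at most exponentially on $X$.
\end{lemma}

\begin{proof}
Let $Y$ be a Jacobi tensor along $c_v$ with $Y(0)=\id$ and $Y'(0)$ symmetric. Then
\begin{equation}\label{eq:unique}
\det Y(t)\equiv e^{ht}\quad\Longleftrightarrow\quad Y'(0)=U(v).
\end{equation}
Indeed, if $Y$ is nowhere singular then $Y'(0)\le U(v)$, and here the traces agree. So the graph of the continuous map $U$ is the zero set of the analytic function $\int_0^1(\det Y-e^{ht})^2dt$. Therefore $U$ is analytic off a closed null set \cite{BM}.

Let $U$ be analytic near $\nabla b_\xi(x_0)$. Parametrize nearby boundary points by $w$ in a small cube, using their directions at $x_0$, and normalize $b$ at $x_0$. Integrating $\nabla^2b=U(\nabla b)$ shows that $b$ is analytic in $(w,x)$ for $x$ near $x_0$. Expand $b$ in Chebyshev polynomials of $w$. The coefficients $f_k(x)$, $k\ne0$, are harmonic on $X$. They are $O(d(x_0,x))$ everywhere and $O(e^{-\delta|k|})$ near $x_0$. The three balls inequality is uniform by Lemma \ref{lem:reg}. Iterating it along a geodesic gives
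$$|f_k(x)|\le C(1+d)\exp(-\delta'|k|e^{-Cd}),\qquad d=d(x_0,x).$$
Together with interior analytic estimates, this proves joint analyticity and the growth bound. The Jacobian of $w\mapsto\nabla b(x)$ does not vanish, by \eqref{eq:conf}.
\end{proof}

Let $\xi\ne\eta$ be regular, with coordinates $w,w'$ centred at them, and let $c$ be the geodesic from $\eta$ to $\xi$. On a transversal to $c$, the function $b_\xi+b_\eta$ has a nondegenerate minimum with Hessian $D$. By the implicit function theorem $m$ is analytic near $(\xi,\eta)$, and for $x$ on $c$
\begin{equation}\label{eq:quad}
m_x(\xi(w),\eta(w'))=\tfrac12\langle D(Y_+w+Y_-w'),Y_+w+Y_-w'\rangle+O(|w|^3+|w'|^3).
\end{equation}
Here $Y_+$ and $Y_-$ are the invertible unstable and stable Jacobi tensors that describe the displacement of the geodesic. In particular $\partial_w\partial_{w'}m$ is invertible.

\subsection{Algebraic dependence on the direction}

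\begin{lemma}\label{lem:alg}
Let $B$ be a coordinate ball of regular points. For each $k$ there is $C_k$ such that, for all $x\in X$ and $d\ge1$, the monomials of degree at most $d$ in the components of $\nabla b_\xi(x),\dots,\nabla^kb_\xi(x)$ span a space of functions of $\xi\in B$ of dimension at most $C_kd^{n-1}$.
\end{lemma}

\begin{proof}
Such a bound says that certain determinants vanish, whose entries are monomials evaluated at points of $B$. These determinants are analytic in $x$ and the frame. So it suffices to prove the bound on an open subset of $X$.

Fix $x$. The Taylor coefficients of $\det Y$ at $0$ are polynomials in $(v,Y'(0))$. By \eqref{eq:unique}, the graph of $U$ over $S_xX$ is a real algebraic set, and its dimension is $n-1$. This gives the bound for $k=2$ with a constant depending on $x$. By Baire's theorem one constant works on an open set, and hence everywhere.

Let $\mathcal K$ be the field of fractions of the analytic functions on a coordinate ball $O\subset X$. Regard the derivatives of $b$ as functions on $O\times B$. By the case $k=2$, the $\partial_ib$ and $\partial_i\partial_jb$ have transcendence degree at most $n-1$ over $\mathcal K$. The $\partial_ib$ alone have transcendence degree $n-1$. So the $\partial_i\partial_jb$ are algebraic over $\mathcal K(\partial_ib)$. Differentiating minimal polynomials shows the same for all higher derivatives. The derivatives of order $1,\dots,k$ therefore generate a $\mathcal K$-algebra of dimension $n-1$, and its Hilbert function is $O(d^{n-1})$.
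\end{proof}

\section{The Green kernel at high energy}\label{sec:green}

For $\kappa\in\C$ we always write
$$s=h/2+\kappa,\qquad\sigma=h/2-\kappa .$$
The operator $L_\kappa=-\Delta-h^2/4+\kappa^2$ annihilates $e^{-sb_\xi}$ and $e^{-\sigma b_\xi}$. Since $L_0$ has a positive solution, $L_0\ge0$. So for $\Re\kappa>0$ the operator $L_\kappa$ has a symmetric $L^2$ Green kernel $G_\kappa$, holomorphic in $\kappa$.

\begin{prop}\label{prop:green}
There is $\lambda_0$ such that $G_\kappa$ extends continuously to $\Re\kappa\ge0$, $|\kappa|\ge\lambda_0$. For such $\kappa$, the function $e^{sd(x,y)}G_\kappa(x,y)$ is bounded on $\{d(x,y)\ge1\}$. As $y\to\xi\in\partial X$, the function $e^{sd(o,y)}G_\kappa(x,y)$ has a limit $\gamma_\kappa(x,\xi)$, and its gradient in $y$ tends to $0$. All this is locally uniform in $\kappa$.
\end{prop}

\begin{proof}
Put $r=d(x,\cdot)$. On $\{r\le2\}$ take a Hadamard parametrix of high order \cite[Section 17.4]{Ho}. By the asymptotics of Bessel functions, on $\{1\le r\le2\}$ it equals
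$$s^{(n-3)/2}e^{-sr}\sum_{j\le J}w_js^{-j},\qquad\text{where}\quad2\partial_rw_j+(\Delta r-h)w_j=\Delta w_{j-1},\quad w_{-1}=0,$$
up to a high negative power of $|\kappa|$. Extend the $w_j$ to $\{r\ge1\}$ by these transport equations. By Lemma \ref{lem:transport} and induction, each $w_j$ is bounded and $dw_j$ is small. Applying $L_\kappa$ to the sum leaves only $-s^{(n-3)/2-J}e^{-sr}\Delta w_J$. Gluing with a cutoff, we obtain a kernel $K$ and $\epsilon>0$ with
$$L_\kappa K(x,\cdot)=\delta_x-E(x,\cdot),\qquad|E(x,y)|\le C|\kappa|^{-1}e^{-(\Re s+2\epsilon)d(x,y)}$$
for $\Re\kappa\ge0$, $|\kappa|\ge1$.

If $\zeta$ is the endpoint of the ray from $x$ through $y$, then $d(z,y)\ge d(x,y)+b_\zeta(z)-b_\zeta(x)$. So \eqref{eq:sphere} gives, for $a\ge h/2$,
\begin{equation}\label{eq:conv}
\int_{d(x,z)\ge T}e^{-(a+\epsilon)d(x,z)}e^{-ad(z,y)}dz\le Ce^{-\epsilon T/2}e^{-ad(x,y)}.
\end{equation}
By the triangle inequality, the constant for $a=h/2$ works for all $a$. Hence for large $|\kappa|$ the Neumann series $\tilde E=\sum_{k\ge1}E^k$ converges, with $|\tilde E|\le Ce^{-(\Re s+\epsilon)d}$. The fundamental solution $K+\tilde EK$ is $O(e^{-\Re s\,d})$ off the diagonal. For $\Re\kappa>0$ it is square integrable at infinity, so it equals $G_\kappa$.

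Since $dw_j$ is small, $w_j$ extends continuously to $\partial X$. So $e^{sd(o,y)}K(z,y)$ converges as $y\to\xi$, and \eqref{eq:conv} lets us pass to the limit in $\tilde EK$. Finally, $f=e^{sr}G_\kappa(x,\cdot)$ with $r=d(o,\cdot)$ solves $\Delta f-2s\partial_rf=s(\Delta r-h)f$. Interior estimates give $\nabla f\to0$.
\end{proof}

By \eqref{eq:conf}, the \emph{spherical function}
$$\varphi_\kappa(p,x)=\int e^{-sb_\xi(p)-\sigma b_\xi(x)}d\mu(\xi)$$
does not depend on $o$, and $\varphi_{h/2}=1$. It is entire in $\kappa$.

\begin{prop}\label{prop:scat}
There is a holomorphic function $\cc$ on $\{\Re\kappa>0\}$ such that for all $x$ and $\eta$
\begin{equation}\label{eq:scat}
\int e^{\sigma m(\xi,\eta)}e^{-sb_\xi(x)}d\mu(\xi)=\cc(\kappa)e^{-\sigma b_\eta(x)}.
\end{equation}
The function $\kappa\cc(\kappa)$ extends holomorphically to $\Re\kappa>-\alpha$, and it is $O(1+|\kappa|)$ for $\Re\kappa\ge-\alpha/2$. Moreover $\varphi_\kappa=\varphi_{-\kappa}$, and for $\kappa\in i\R$ with $|\kappa|\ge\lambda_0$
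\begin{equation}\label{eq:stone}
\varphi_\kappa=2\kappa C_0\,\cc(\kappa)\cc(-\kappa)\,(G_\kappa-G_{-\kappa}).
\end{equation}
\end{prop}

\begin{proof}
Let $\kappa$ first be real and large. Suppose that $u$ solves $L_\kappa u=0$ and is integrable on a slab between two level sets of $b_\xi$. Testing against functions of $b_\xi$ shows that $\int_{b_\xi=t}u$ is a combination of $e^{st}$ and $e^{\sigma t}$. Now $G_\kappa(x,\cdot)$ is integrable on $X$, and $e^{-sb_\eta}$ is integrable on horoballs centred at $\xi\ne\eta$. Therefore
\begin{equation}\label{eq:radon}
2\kappa\int_{b_\xi=t}G_\kappa(x,\cdot)=\begin{cases}e^{s(t-b_\xi(x))},&t<b_\xi(x),\\ e^{\sigma(t-b_\xi(x))},&t>b_\xi(x),\end{cases}
\qquad\int_{b_\xi=t}e^{-sb_\eta}=\iota(\xi,\eta)e^{sm(\xi,\eta)+st}
\end{equation}
with some $\iota(\xi,\eta)>0$. As $y\to\xi$ we have $e^{-sb_\eta(y)}\sim e^{sm(\xi,\eta)}e^{-sd(o,y)}$. Letting $t\to-\infty$ in \eqref{eq:radon} gives
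$$2\kappa\,\iota(\xi,\eta)\,\gamma_\kappa(x,\xi)=e^{-sb_\xi(x)} .$$
So $\iota$ does not depend on $\eta$. The field $se^{-s(b_\xi+b_\eta)}(\nabla b_\xi-\nabla b_\eta)$ is divergence free, and it is integrable outside two disjoint horoballs centred at $\xi$ and $\eta$. Its fluxes through the two horospheres are $2\kappa e^{sm}\iota(\xi,\eta)$ and $2\kappa e^{sm}\iota(\eta,\xi)$. Hence $\iota$ is symmetric, and so it is constant.

Map $\{b_\eta=0\}$ to $\partial X$ along $\nabla b_\eta$. This sends the area measure to $C_0e^{hm(\xi,\eta)}d\mu(\xi)$. To see this, let $q$ be at distance $r$ on the ray from $o$ to $\eta$. Compute the limit of $e^{hr}\mu_q$ once on the sphere $S_r(q)$ and once by \eqref{eq:conf}.

Now use the first formula of \eqref{eq:radon} for $\eta$, and let $t\to+\infty$. Along the flow lines, $d(o,\cdot)-b_\eta$ decreases to $m(\xi,\eta)$, so dominated convergence applies. We obtain \eqref{eq:scat} with $\cc=\iota/C_0$, and
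\begin{equation}\label{eq:gamma}
2\kappa C_0\cc(\kappa)\gamma_\kappa(x,\xi)=e^{-sb_\xi(x)}.
\end{equation}
Both identities extend by analytic continuation, using \eqref{eq:shadow}. Integrating \eqref{eq:scat} in $\eta$, and using its case $x=o$, shows that $\varphi_\kappa$ is even. Differentiating \eqref{eq:scat} along $\nabla b_\eta$ gives
\begin{equation}\label{eq:jost}
2\kappa\cc(\kappa)=s\int\big(1-\langle\nabla b_\xi,\nabla b_\eta\rangle(x)\big)e^{\sigma m_x(\xi,\eta)}d\mu_x(\xi).
\end{equation}
By \eqref{eq:angle} the bracket is $O(e^{-\alpha m_x})$, so \eqref{eq:shadow} yields the continuation and the bound. Finally, apply Green's formula to $G_\kappa(p,\cdot)$ and $G_{-\kappa}(x,\cdot)$ on large balls. It gives $G_{-\kappa}-G_\kappa=2\kappa C_0\int\gamma_\kappa(p,\xi)\gamma_{-\kappa}(x,\xi)d\mu$, which is \eqref{eq:stone} by \eqref{eq:gamma}.
\end{proof}

For $u\in C(\partial X)$ put $\mathcal P_\kappa u(x)=\int e^{-sb_\xi(x)}u(\xi)d\mu(\xi)$.

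\begin{lemma}\label{lem:inj}
For $\kappa\in i\R$ we have $\kappa\cc(\kappa)\ne0$, and $\mathcal P_\kappa$ is injective.
\end{lemma}

\begin{proof}
Let $c$ be a geodesic from $\eta$ to $\zeta$ with $c(0)=o$, and let $x=c(r)$. By \eqref{eq:conf}, $e^{\sigma r}(\partial_r+s)\mathcal P_\kappa u(x)$ is the right side of \eqref{eq:jost} with the extra factor $e^{-\sigma m(\xi,\eta)}u(\xi)$ under the integral. This factor is bounded, so the set $\{m_x>r\}$ contributes $O(e^{-\alpha r})$. On the complement $(\xi|\zeta)\ge r/2-C$. By \eqref{eq:holder} and $m(\zeta,\eta)=0$,
$$e^{\sigma r}(\partial_r+s)\mathcal P_\kappa u(c(r))\to2\kappa\cc(\kappa)u(\zeta),$$
uniformly and exponentially fast if $u=1$. So the first claim implies the second.

At $\kappa=0$ the right side of \eqref{eq:jost} is positive. Suppose that $\cc(\kappa)=0$ for some imaginary $\kappa\ne0$. The function $\phi_\kappa=\mathcal P_\kappa1$ is even in $\kappa$, hence real. Taking the imaginary part of $(\partial_r+s)\phi_\kappa$ gives $\phi_\kappa=O(e^{-(h/2+\epsilon)r})$ for some $\epsilon>0$. By \eqref{eq:sphere} and Green's formula, $\int\phi_\kappa\phi_{\kappa'}=0$ for imaginary $\kappa'\ne\pm\kappa$. Letting $\kappa'\to\kappa$ gives $\phi_\kappa=0$, although $\phi_\kappa(o)=1$.
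\end{proof}

Let $u$ be smooth with compact support in the regular set. Define
$$\mathcal S_\kappa u(\zeta)=\frac1{\cc(\kappa)}\int e^{\sigma m(\xi,\zeta)}u(\xi)d\mu(\xi)=u(\zeta)+\frac1{\cc(\kappa)}\int e^{\sigma m(\xi,\zeta)}\big(u(\xi)-u(\zeta)\big)d\mu(\xi).$$
The first expression is meromorphic for $\Re\kappa>0$. By \eqref{eq:angle}, \eqref{eq:shadow} and Lemma \ref{lem:inj}, the second continues it holomorphically across $i\R$, with values in $C(\partial X)$. Since $\cc$ has a pole at $0$, and by \eqref{eq:scat},
\begin{equation}\label{eq:S}
\mathcal S_0u=u,\qquad\mathcal P_\kappa\mathcal S_\kappa u=\mathcal P_{-\kappa}u .
\end{equation}

\section{Plane waves of real frequency are independent}\label{sec:indep}

For $\lambda>0$ and $\kappa=i\lambda$ put $e_1(b)=e^{-\sigma b}$ and $e_2(b)=e^{-sb}$. For $\lambda=0$ put $e_1(b)=be^{-hb/2}$ and $e_2(b)=e^{-hb/2}$. A \emph{relation} of order $N$ and frequency $\lambda$ at a regular point $\xi$ is a linear dependence among the functions
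$$x\mapsto\partial_\xi^Ie_1(b_\xi(x)),\qquad x\mapsto\partial_\xi^Ie_2(b_\xi(x)),\qquad|I|\le N .$$
Its existence depends neither on the coordinates nor on $o$.

\begin{prop}\label{prop:indep}
Let $B$ be a coordinate ball of regular points. The points of $B$ at which there is no relation are dense in $B$.
\end{prop}

Assume that this fails. The set of points with a relation of order $N$ and frequency at most $N$ is closed in $B$. By Baire's theorem it has interior points for some $N$, which we fix. On the interior, the least such frequency is lower semicontinuous. So it is continuous at some interior point $\xi_0$. Let $\lambda$ be its value there.

Let $\Omega$ be the space of all smooth limits $(X',x,e)$ of sequences $(X,x_j,e^j)$, where $x_j\to\xi_0$ and $e^j$ is an orthonormal frame at $x_j$. It is compact and metrizable, and it is invariant under changes of base point and frame.

\subsection{The relation passes to the limit}

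\begin{lemma}\label{lem:limit}
In every $X'$ occurring in $\Omega$, the bound of Lemma \ref{lem:alg} holds with $\partial X'$ in place of $B$. There is a relation of order $N$ and frequency $\lambda$ at each regular point of $\partial X'$.
\end{lemma}

\begin{proof}
By \eqref{eq:angle}, the complement of any neighbourhood of $\xi_0$ is seen from $x_j$ under an angle tending to $0$. The first claim follows, since rank bounds pass to limits.

Let $f_j(w)$ be a component of $\nabla^kb(x_j)$. Here $w$ is the orthogonal projection of $\nabla b(x_j)$ to a hyperplane, and it ranges over a small cube of directions that are regular in $X'$ and stay away from the shrinking cap. Then $f_j$ converges uniformly to the corresponding function $f$ of $X'$. By Lemma \ref{lem:alg}, $f_j$ is an algebraic function of bounded degree. The same is then true of each of its derivatives. So on almost every coordinate line, each derivative changes sign a bounded number of times.

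Suppose that smooth functions on an interval have a bounded number of inflection points and converge in measure to a smooth function. Then their derivatives converge in measure, as one sees by reduction to convex functions. By induction and Fubini's theorem, every derivative of $f_j$ converges in measure to that of $f$.

By analyticity, a relation exists if and only if the maximal minors of the matrix of Taylor coefficients at the base point vanish. These minors are continuous functions of the derivatives just considered and of the frequency, if we use the basis $e^{-hb/2}\cos\lambda b$, $e^{-hb/2}\lambda^{-1}\sin\lambda b$. The frequencies tend to $\lambda$, so the minors vanish in the limit.
\end{proof}

\subsection{A local dilation of the boundary}

Let $\mathcal J_k$ be the space of $k$-jets of functions at $0\in\R^{n-1}$, modulo constants. Let $\mathcal G_k$ be the real algebraic group of $k$-jets of pairs $(f,a)$, where $f$ is a local diffeomorphism fixing $0$ and $a$ is a function with $a(0)=0$. It acts affinely on $\mathcal J_k$ by $\beta\mapsto\beta\circ f+a$. An element of its Lie algebra is \emph{hyperbolic} if it is diagonalizable with real eigenvalues in every algebraic representation.

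\begin{lemma}\label{lem:dil}
Some $X'$ occurring in $\Omega$ has the following property. Near almost every $\xi\in\partial X'$ there are an analytic vector field $V$ and an analytic function $a$ such that $V(\xi)=0$, $\operatorname{div}V(\xi)\ne0$, every jet of $(V,a-a(\xi))$ at $\xi$ is hyperbolic, and
\begin{equation}\label{eq:killing}
(V_\zeta+V_{\zeta'})\,m(\zeta,\zeta')=a(\zeta)+a(\zeta').
\end{equation}
\end{lemma}

\begin{proof}
A point $(X',x,e)\in\Omega$ determines $\xi\in\partial X'$ by requiring that $\nabla b_\xi(x)$ be the last frame vector. If $\xi$ is regular, the other components of $\nabla b_\zeta(x)$ form a chart at $\xi$. In this chart put
$$\Sigma_k=\{\text{$k$-jet of }-m_x(\cdot,\zeta)\text{ at }\xi\ :\ \zeta\ne\xi\}\subset\mathcal J_k .$$
Changing $(x,e)$ with $\xi$ fixed moves $\Sigma_k$ by an element of $\mathcal G_k$. By \eqref{eq:conf}, its Jacobian has modulus $e^{\pm h(b_\xi(x)-b_\xi(x'))}$, where $x'$ is the new base point. All these objects are measurable on $\Omega$, since derivatives are limits of continuous difference quotients.

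\emph{Step 1: recurrence.} Move the base point to its unit sphere according to harmonic measure, and choose a new frame uniformly. This is a Feller Markov chain on $\Omega$, so it has a stationary probability measure $\nu$. By Lemma \ref{lem:regular}, $\xi$ is regular $\nu$-almost surely.

Start the chain with law $\nu$ at $x_0=o$, run it to $x_t$, and choose $\xi$ with law $\mu_{x_t}$. Since $e^{-hb_\xi}$ is harmonic, $\xi$ has law $\mu_o$ given the starting point. So both $(X',o,\xi)$ and $(X',x_t,\xi)$, completed by random frames, have law $\nu$. The functions $e^{-hb/2}$ are uniformly strictly superharmonic, so $d(o,x_t)\to\infty$ in probability. By \eqref{eq:shadow} at $x_t$, the distance from $x_t$ to the ray $[o,\xi)$ exceeds $\ell$ with probability $O(e^{-h\ell})$.

Fatou's lemma now gives the following. For $\delta>0$ there is $\ell$ such that, whenever $\nu(K)>1-\delta$, a set of starting points of measure at least $1-2\delta$ admits frames $(X',y_j,e^j)\in K$ that determine the same $\xi$ and satisfy
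$$d_j=d(o,y_j)\to\infty,\qquad d(y_j,[o,\xi))\le\ell .$$

\emph{Step 2: the Zariski closure $Z_k$ of $\Sigma_k$ has dimension at most $n-1$, almost surely.} Choose $K$ so that the harmonic functions $\partial_\xi^I(b_\xi-b_\xi(x))$, $1\le|I|\le k$, are uniformly bounded on the ball of radius $\ell+2$ about the base point $x$. Let $q_j\in[o,\xi)$ be within distance $\ell$ of $y_j$, and let $\eta$ be the backward endpoint of this geodesic.

Fix $\zeta\ne\xi$. By \eqref{eq:angle}, the harmonic function $\psi=b_\zeta-b_\eta$, normalized to vanish at $q_j$, is $O(e^{-\alpha d_j})$ with all derivatives on the unit ball about $q_j$. Up to a constant, $-m_{y_j}(\xi',\zeta)$ is the nondegenerate critical value of $b_{\xi'}-b_{\xi'}(y_j)+b_\eta+\psi$ on a transversal through $q_j$. Its $k$-jet at $\xi'=\xi$ is a smooth function of the critical point and of the $k$-jet of $\psi$ there, with bounds independent of $j$. The critical point lies within $O(e^{-\alpha d_j})$ of $q_j$. By Taylor's formula, for every $l$ this $k$-jet is a polynomial of degree at most $l$ in $\nabla b_\zeta(q_j),\dots,\nabla^{k+l}b_\zeta(q_j)$, up to $O(e^{-l\alpha d_j})$. The polynomial does not depend on $\zeta$.

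Returning to the chart and normalization at $o$ is an affine map of norm $O(e^{Cd_j})$, by Lemma \ref{lem:regular}. Fix $l>C/\alpha$. Then the parametrization of $\Sigma_k$ is a pointwise limit of polynomials of degree at most $l$ in these derivatives. By Lemma \ref{lem:limit}, the Hilbert function of $\Sigma_k$ is $O(d^{n-1})$.

\emph{Step 3: the stabilizer.} Let $\Lambda$ be the space of polynomials of degree at most $d$ vanishing on $\Sigma_k$. The orbits of $\mathcal G_k$ on the Grassmannian are locally closed. Hence we can write $\Lambda=g(\Lambda)\Lambda_*$, where $g$ is measurable and $\Lambda_*$ depends only on the orbit \cite[Sections 2.1, 3.1 and Appendix A]{ZiR}. Choose $K$ on which $g$ takes values in a compact set. The Jacobians of the transitions from $o$ to $y_j$ leave every compact subset of $\R^*$. So the Jacobian is unbounded on the stabilizer of $\Lambda$, almost surely and for all $k,d$. For large $d$ this is the stabilizer of $Z_k$. We fix $X'$ for which this conclusion and Step 2 hold at almost every $\xi$.

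The stabilizer of $Z_k$ has finitely many components, so its Lie algebra contains elements $(V,a)$ with $\operatorname{div}V(\xi)=1$. These elements form an inverse system of nonempty finite dimensional affine spaces, which has a nonempty limit. Take an element of the limit and replace each jet by its hyperbolic Jordan component. These components lie in the same Lie algebras, are compatible with one another, and have the same divergence. We obtain a formal pair $(V,a)$ with hyperbolic jets, tangent to every $Z_k$.

\emph{Step 4: convergence.} By \eqref{eq:quad}, the regular points $\zeta\ne\xi$ parametrize an immersed $(n-1)$-manifold in $Z_k$. By Step 2, it is locally open in $Z_k$ on a dense set. So $(V,a)$ is tangent to it. This means that there are an analytic vector field $W$ (determined by $k=1$) and an analytic function $\tilde a$ of $\zeta$ such that
$$V_{\xi'}m(\xi',\zeta)+W_\zeta m(\xi',\zeta)=a(\xi')+\tilde a(\zeta)$$
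as formal power series in $\xi'$ at $\xi$. Suitable differences $m(\cdot,\zeta_i)-m(\cdot,\zeta_0)$ form a coordinate system at $\xi$, and $V$ maps them to convergent series. So $V$ converges on a small ball $B'$, and then so does $a$. Since $n\ge3$, the set $B'\setminus\{\zeta\}$ is connected, and the identity holds on all of it.

Let $\zeta\in B'\setminus\{\xi\}$. For a short time, the flow of $(V,W)$ changes $m(\xi',\zeta)$ by a bounded amount. Let $\xi'\to\zeta$. Since $m$ is infinite only on the diagonal, $W(\zeta)=V(\zeta)$. The symmetry of $m$ now shows that $a-\tilde a$ is constant. Adding a constant to $a$ gives \eqref{eq:killing}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:indep}}

We work in the manifold $X'$ of Lemma \ref{lem:dil}. Put $\mathcal L=\mathcal S_{i\lambda}$ if $\lambda>0$, and $\mathcal L=\frac12\partial_\kappa\mathcal S_\kappa|_{\kappa=0}$ if $\lambda=0$. Consider pairs $(T,T')$ of analytic differential operators of order at most $N$ on an open set $O$ of regular points. Let $\mathcal R(O)$ consist of those satisfying
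$$\mathcal L\,T^t\psi=T'^t\psi\ \text{ on }O\qquad\text{for all }\psi\in C_c^\infty(O),$$
with transposes taken relative to $\mu$. This is a module over the analytic functions, and $T=0$ implies $T'=0$.

By Lemma \ref{lem:limit}, on some $O$ there is a nonzero analytic pair with $Te_1(b_\xi(x))=T'e_2(b_\xi(x))$ for all $x$. Integrate against $\psi$ and use \eqref{eq:S}, or its derivative at $\kappa=0$ if $\lambda=0$. By Lemma \ref{lem:inj}, this pair belongs to $\mathcal R(O)$. Hence $T\ne0$. If $\lambda>0$, the same lemma gives $T'\ne0$.

Let $\mathcal R_\xi$ be the space of values at $\xi$ of local sections. Shrink $O$ so that $\mathcal R_\xi$ and its projection to the first component have constant dimension. Then this projection is injective. Choose $\xi\in O$ as in Lemma \ref{lem:dil} at which the operators just shown to be nonzero do not vanish.

The flow $f_\tau$ of $V$ satisfies $m(f_\tau\zeta,f_\tau\zeta')=m(\zeta,\zeta')+a_\tau(\zeta)+a_\tau(\zeta')$, where $a_\tau=\int_0^\tau a\circ f_t\,dt$. Let $j_\tau$ be its Jacobian for $\mu$. For $u$ supported near $\xi$, a change of variables gives near $\xi$
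$$\mathcal S_\kappa\big(j_\tau e^{\sigma a_\tau}\,u\circ f_\tau\big)=e^{-\sigma a_\tau}(\mathcal S_\kappa u)\circ f_\tau .$$
At $\kappa=0$ this says $j_\tau=e^{-ha_\tau}$. In particular $a(\xi)\ne0$.

Identify a pair $(T,T')$ with the functional $\beta\mapsto Te_1(\beta)-T'e_2(\beta)$ on germs of functions. The last formula at $\kappa=i\lambda$, or its derivative at $0$, says that $\mathcal R$ is preserved by the substitution $\beta\mapsto\beta\circ f_\tau+a_\tau$.

On the functionals at $\xi$, the generator of these substitutions is a sum of two commuting terms. One comes from $(V,a-a(\xi))$ and is hyperbolic. The other is $a(\xi)$ times the generator of $\beta\mapsto\beta+\mathrm{const}$. Up to the real scalar $-h/2$, the latter generator is
$$(T,T')\mapsto(i\lambda T,-i\lambda T')\quad(\lambda>0),\qquad(T,T')\mapsto(0,-T)\quad(\lambda=0).$$
By the Jordan decomposition, this map preserves $\mathcal R_\xi$. In both cases $\mathcal R_\xi$ then contains a nonzero pair whose first component is zero. This contradicts injectivity of the projection. \qed

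\section{Expansion of the spherical function along a geodesic}\label{sec:exp}

We return to $X$. Let $\xi\ne\eta$ be regular points, with no relation at $\xi$. Let $c$ be the geodesic from $\eta$ to $\xi$, and take $o=c(0)$. In this section
$$p=c(t),\qquad r=t+b_\xi(x),\qquad t\to\infty,$$
and $x$ ranges over an arbitrary fixed compact set. We put
$$\Phi(\kappa)=e^{hr/2}\varphi_\kappa(p,x),\qquad F(\kappa)=2\kappa C_0\cc(\kappa)e^{hr/2}G_\kappa(p,x).$$

The meromorphic functions of $\kappa$ below have poles of bounded order in a discrete set independent of $(t,x)$. Unless stated otherwise, estimates for them are locally uniform off this set. By Cauchy's formula, such an estimate also bounds the principal parts. For rational functions with fixed denominator and bounded degree, it bounds all coefficients of the numerator. Constants may depend on everything except $t$ and $x$.

\subsection{Rational approximations}

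Choose coordinates $w,w'$ centred at $\xi,\eta$. For $|I|,|I'|\le N$, evaluate at the origin
$$\mathcal M_{II'}=\partial_w^I\partial_{w'}^{I'}e^{sm},\qquad u_I=\partial_w^Ie^{-s(b_{\xi(w)}(x)-b_\xi(x))},\qquad u'_{I'}=\partial_{w'}^{I'}e^{-s(b_{\eta(w')}(p)-t)},$$
and define
$$Q_N(\kappa)=u'^{\top}\mathcal M^{-1}u .$$
We also need the normalized volume density
$$\theta(a,t)=e^{-h(t-a)}\det D\cdot\det A_{c'(a)}(t-a).$$

In \eqref{eq:quad}, the Wronskian $Y_+^*DY_-$ is constant. We choose $w'$ so that it equals $\id$. Then $\Gamma=Y_+^{-1}Y_-$ satisfies
$$\Gamma=Y_-^*DY_-,\qquad\Gamma^{-1}=Y_+^*DY_+,\qquad\Gamma'=-(Y_+^*Y_+)^{-1}<0 .$$
The Jacobi tensor $Y_+(t)Y_+(a)^{-1}-Y_-(t)Y_-(a)^{-1}$ vanishes at $t=a$ with derivative $D$. Hence
\begin{equation}\label{eq:theta}
\theta(a,t)=\det\big(\id-\Gamma(t)\Gamma(a)^{-1}\big).
\end{equation}

\begin{lemma}\label{lem:Q}
Let $\epsilon=\alpha/2$. The function $Q_N$ is rational, with denominator independent of $(t,x)$, and $Q_N=1+O(e^{-\epsilon t})$. If $x=c(a)$, then $Q_N$ is finite at $\infty$ and
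$$Q_N(\infty)=\theta(a,t)^{-1/2}+O(e^{-\epsilon Nt}).$$
\end{lemma}

\begin{proof}
Multiply the function defining $u$ by $e^{-sm(w,0)}$, the one defining $u'$ by $e^{-sm(0,w')}$, and the one defining $\mathcal M$ by both. This does not change $Q_N$. Neither does rescaling $w$ and $w'$ by $s^{-1/2}$. Let $x=c(a)$ and $s\to\infty$. By \eqref{eq:quad}, the jets of the three functions converge to those of
$$e^{-\langle\Gamma(a)^{-1}w,w\rangle/2},\qquad e^{-\langle\Gamma(t)w',w'\rangle/2},\qquad e^{\langle w,w'\rangle}.$$
So $\det\mathcal M\not\equiv0$. By the Gaussian integral formula, $Q_N(\infty)$ is the Taylor polynomial of degree $\lfloor N/2\rfloor$ in $\Gamma(t)$ of $\det(\id-\Gamma(t)\Gamma(a)^{-1})^{-1/2}$. Since $\Gamma(t)=O(e^{-2\alpha t})$, the last claim follows.

The number $b_{\eta(w')}(p)$ is the nondegenerate minimum of $b_{\eta(w')}+d(\cdot,p)$ on a transversal through $o$. By Lemma \ref{lem:transport}, its derivatives in $w'$ are bounded independently of $t$. Then \eqref{eq:holder} and interpolation give
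\begin{equation}\label{eq:Ck}
b_{\eta(w')}(p)-t+m(0,w')=O(e^{-\epsilon t})\qquad\text{in every }C^k\text{ norm}.
\end{equation}
Thus $u'_{I'}=\mathcal M_{0I'}+O(e^{-\epsilon t})$. Since $u_0=1$, we get $Q_N=1+O(e^{-\epsilon t})$.
\end{proof}

\begin{lemma}\label{lem:line}
Let $\kappa_0>h+1$, and let $N$ be large in terms of $\kappa_0$. Then on the line $\Re\kappa=\kappa_0$
\begin{equation}\label{eq:line}
\Phi(\kappa)=\cc(\kappa)e^{\kappa r}Q_N(-\kappa)+O(e^{(1-\kappa_0)t}).
\end{equation}
After multiplication by the denominator, the constant grows polynomially in $|\kappa|$.
\end{lemma}

\begin{proof}
We suppress polynomial factors in $|\kappa|$ and put $s_0=\Re s$. Let $\chi$ be a cutoff that equals $1$ near $\xi$ and is supported in the chart, away from $\eta$. We have
\begin{equation}\label{eq:conc}
|e^{-sb_\zeta(p)}|\le Ce^{-s_0t+2s_0(\xi|\zeta)}.
\end{equation}
Since $|e^{\sigma m}|\le1$, \eqref{eq:scat} shows that
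$$\cc(\kappa)e^{-\sigma b_{\eta(w')}(p)}-\int\chi(\zeta)e^{\sigma m(\zeta,\eta(w'))}e^{-sb_\zeta(p)}d\mu(\zeta)$$
is $O(e^{-s_0t})$ for small $w'$. By \eqref{eq:Ck}, it is $O(e^{s_0t})$ in every $C^k$ norm. By interpolation it is $O(e^{(1-s_0)t})$ in $C^N$.

Let $z=\mathcal M^{-1}u$, formed with $\sigma$ in place of $s$. The function
$$e^{-\sigma b_{\xi(w)}(x)}-e^{-\sigma b_\xi(x)}\sum z_{I'}\partial_{w'}^{I'}e^{\sigma m}(w,0)$$
is $O(|w|^N)$, hence $O(e^{-\alpha N(\xi|\xi(w))})$. If $\alpha N\ge2s_0$, its integral against $\chi e^{-sb(p)}d\mu$ is $O(e^{-s_0t})$, by \eqref{eq:conc}. The contribution of $1-\chi$ to $\varphi_\kappa(p,x)$ obeys the same bound. Therefore $\varphi_\kappa(p,x)=\cc(\kappa)e^{-\sigma r}Q_N(-\kappa)+O(e^{(1-s_0)t})$.
\end{proof}

In particular, for every $M$ we have
\begin{equation}\label{eq:NN}
Q_N-Q_{N'}=O(e^{-Mt})\qquad\text{for all }N,N'\ge N(M).
\end{equation}

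\begin{lemma}\label{lem:add}
The function $\cc$ extends meromorphically to $\C$. For $\kappa_0$ and $N$ as in Lemma \ref{lem:line}, on the strip $|\Re\kappa|\le\kappa_0$
$$\Psi_N(\kappa):=\Phi(\kappa)-\cc(\kappa)e^{\kappa r}Q_N(-\kappa)-\cc(-\kappa)e^{-\kappa r}Q_N(\kappa)=O(e^{(1-\kappa_0)t}).$$
\end{lemma}

\begin{proof}
First take $x=o$. Let $P$ be an even polynomial divisible by $\kappa$ times the denominator of $Q_N$, and let $\psi=Pe^{\kappa^2}$. Define
$$k_t(y)=\frac1{2\pi i}\int_{\Re\kappa=\kappa_0}\cc(\kappa)Q_N(-\kappa)\psi(\kappa)e^{\kappa y}d\kappa ,$$
and define $k_\infty$ in the same way with $1$ in place of $Q_N$. Shifting the contour to $\Re\kappa=-\epsilon$ gives $k_t(y)=O(e^{-\epsilon y})$ and $k_t(y)-k_\infty(y)=O(e^{-\epsilon t})$ for $y\ge0$.

Since $\Phi\psi$ is entire and even, the integral of $\Phi\psi e^{-\kappa\tau}$ over a vertical line is even in $\tau$. Insert \eqref{eq:line} and take $\tau=\pm(t-y)$, where $0\le y\le t$. We get
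$$k_t(y)=k_t(2t-y)+O(e^{t-\kappa_0y}).$$
For large $\kappa_0$, the choice $t=\kappa_0y/2$ yields $k_\infty(y)=O(e^{-\epsilon\kappa_0y/2})$ as $y\to\infty$. As $y\to-\infty$, $k_\infty$ decays faster than any exponential. So its Laplace transform $\cc\psi$ is holomorphic for $\Re\kappa>-\epsilon\kappa_0/2$, and it is bounded on closed substrips. Since $\kappa_0$ is arbitrary, $\cc$ is meromorphic on $\C$. In each vertical strip it has finitely many poles and is $O(e^{|\Im\kappa|^2})$ at infinity.

Now let $x$ be arbitrary. The function $\Psi_N$ is even. Multiply it by $e^{2\kappa^2}$ and by a polynomial that removes its poles in the strip. By \eqref{eq:line}, the product is uniformly $O(e^{(1-\kappa_0)t})$ on both boundary lines. The maximum principle finishes the proof.
\end{proof}

\subsection{The poles in the closed right half plane are negligible}

Fix $M$ and $N\ge N(M)$, and write $Q=Q_N$. Apply Lemma \ref{lem:add} with much larger parameters, and use \eqref{eq:NN}. On all of $\C$ we obtain
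\begin{equation}\label{eq:add}
\Phi(\kappa)=\cc(\kappa)e^{\kappa r}Q(-\kappa)+\cc(-\kappa)e^{-\kappa r}Q(\kappa)+O(e^{(|\Re\kappa|-M)t}).
\end{equation}

\begin{prop}\label{prop:poles}
The principal parts of $Q$ at its poles with $\Re\kappa\ge0$ are $O(e^{(2-M)t})$. The function $\cc$ has no zeros with $\Re\kappa>0$.
\end{prop}

\begin{proof}
\emph{The open half plane.} Take $\kappa_0$ very large, and $N'$ large in terms of $\kappa_0$. For $\Re\kappa>0$ put
$$H(\kappa)=\cc(-\kappa)\big(F(\kappa)-e^{-\kappa r}Q_{N'}(\kappa)\big).$$
By \eqref{eq:stone}, $H(\kappa)+H(-\kappa)=\Psi_{N'}(\kappa)$ for imaginary $\kappa$ with $|\kappa|\ge\lambda_0$. This identity extends $H$ meromorphically to the annulus $\lambda_0<|\kappa|<\kappa_0$. There $H=O(e^{(1-|\Re\kappa|)t})$, up to the boundary, by Proposition \ref{prop:green} and Lemma \ref{lem:add}.

The arcs $\{|\kappa|=\kappa_0,\ |\Re\kappa|\ge\kappa_0/2\}$ have harmonic measure at least $\delta/\log\kappa_0$, as seen from the circle $|\kappa|=2\lambda_0$. Here $\delta>0$ is independent of $\kappa_0$. Remove the poles with a polynomial and apply the two constants theorem. On that circle we get
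$$H=O\big(e^{(1-\delta\kappa_0/(2\log\kappa_0))t}\big).$$

On compact subsets of the open right half plane, $G_\kappa(p,x)$ is bounded, by the $L^2$ resolvent bound and interior estimates. So $H=O(e^{ht/2})$ there. A second application of the two constants theorem transports the estimate from an arc of the circle to any fixed compact subset of the half plane. The resulting exponential rate tends to infinity with $\kappa_0$. With \eqref{eq:NN} we conclude that
$$e^{\kappa r}F(\kappa)=Q(\kappa)+O(e^{-Mt})\qquad(\Re\kappa>0).$$
The left side is holomorphic, so the principal parts of $Q$ are $O(e^{-Mt})$. By Lemma \ref{lem:Q} and the maximum principle, the left side tends to $1$ at every point. It vanishes wherever $\cc$ does, so $\cc$ has no zeros.

\emph{The imaginary axis.} Write $Q=\sum\rho_I(\kappa)u_I$, where $\rho=u'^\top\mathcal M^{-1}$ does not depend on $x$. Put $B_I(\kappa)=\cc(-\kappa)e^{-\kappa t}\rho_I(\kappa)$ and $b=b_\xi(x)$. By \eqref{eq:add}, near a point $i\lambda$ the sum
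$$\sum_I\big(B_I(\kappa)+B_I(-\kappa)\big)\,\partial_\xi^I\big(e^{-hb/2}\cosh\kappa b\big)-\kappa\big(B_I(\kappa)-B_I(-\kappa)\big)\,\partial_\xi^I\Big(e^{-hb/2}\frac{\sinh\kappa b}\kappa\Big)$$
is holomorphic up to $O(e^{(1-M)t})$.

There is no relation at $\xi$, so the functions of $x$ in this sum are linearly independent at $\kappa=i\lambda$. Evaluating at finitely many points $x$, we can therefore solve for their coefficients, holomorphically in $\kappa$ near $i\lambda$. Thus $\kappa B_I(\kappa)$ is holomorphic up to $O(e^{(1-M)t})$. By Lemma \ref{lem:inj}, $\kappa\cc(-\kappa)$ is holomorphic and nonzero at $i\lambda$. Hence each $\rho_I$ is holomorphic up to $O(e^{(2-M)t})$.
\end{proof}

\section{The volume density is radial}\label{sec:proof}

We keep the geodesic $c$ of Section \ref{sec:exp}. The notation $O(e^{-\infty t})$ means $O(e^{-Mt})$ for every $M$.

\subsection{The density is asymptotically invariant under the flow}

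\begin{prop}\label{prop:asym}
Locally uniformly in $a$ and $\tau$,
$$\theta(a+\tau,t+\tau)-\theta(a,t)=O(e^{-\infty t}).$$
\end{prop}

\begin{proof}
Let $\Phi,Q$ belong to the pair $(c(t),c(a))$, and let $\hat\Phi,\hat Q$ belong to $(c(t+\tau),c(a+\tau))$. Both pairs have the same $r$. Subtract from $Q$ and $\hat Q$ their principal parts in $\{\Re\kappa\ge0\}$. This does not change their values at $\infty$. By Proposition \ref{prop:poles}, \eqref{eq:add} still holds once we replace $M$ by $M-2$. Now $Q$ and $\hat Q$ lie in a fixed finite dimensional space $\mathcal V$ of rational functions that are finite at $\infty$ and have poles only in $\{\Re\kappa<0\}$.

The rational function
$$W(\kappa)=Q(\kappa)\hat Q(-\kappa)-\hat Q(\kappa)Q(-\kappa)$$
is odd, vanishes at $\infty$, and has no imaginary poles. For $\Re\kappa>0$, \eqref{eq:add} gives
\begin{equation}\label{eq:W}
W(\kappa)=\frac{e^{-\kappa r}}{\cc(\kappa)}\big(Q(\kappa)\hat\Phi(\kappa)-\hat Q(\kappa)\Phi(\kappa)\big)+O(e^{-Mt}),
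\end{equation}
and the first term on the right is holomorphic there. So all principal parts of $W$ are $O(e^{-Mt})$, and hence $W=O(e^{-Mt})$.

Let $q=Q-\hat Q$. At $\kappa=h/2$ we have $e^{-\kappa r}\Phi=e^{-\kappa r}\hat\Phi=1$. So \eqref{eq:W} and the maximum principle give $q(h/2)=O(e^{-Mt})$. Since $\hat Q\to1$, we also have
$$W(\kappa)=q(\kappa)-q(-\kappa)+o(\|q\|).$$
The linear map $q\mapsto(q(\kappa)-q(-\kappa),\,q(h/2))$ is injective on $\mathcal V$, because an even element of $\mathcal V$ is constant. Therefore $q=O(e^{-Mt})$. Evaluate at $\infty$, use Lemma \ref{lem:Q}, and take $M$ and $N$ large.
\end{proof}

\subsection{The density is invariant under the flow}

\begin{prop}\label{prop:exact}
The function $\theta(a,t)$ depends only on $t-a$.
\end{prop}

\begin{proof}
By \eqref{eq:theta}, the functions $f_t=\theta(\cdot,t)$ lie in the finite dimensional space $\mathcal E$ spanned by the minors of $\Gamma(\cdot)^{-1}$. Let $\mathcal E_0$ be the smallest subspace from which $f_t$ has distance $O(e^{-\infty t})$. It exists because this property is stable under intersections.

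Let $T_\tau f=f(\cdot+\tau)$. By Proposition \ref{prop:asym}, $f_t$ has distance $O(e^{-\infty t})$ from $T_\tau\mathcal E_0$ as well. So $\mathcal E_0$ is translation invariant, and it consists of exponential polynomials. Let $\tilde f_t$ be the projection of $f_t$ to $\mathcal E_0$. By the same proposition, $T_t\tilde f_t$ converges faster than any exponential. Hence there is an exponential polynomial $g$ such that
$$g_t:=g(t-\cdot)\in\mathcal E_0,\qquad f_t-g_t=O(e^{-\infty t}).$$
Elements of $\mathcal E$ grow at most exponentially, so $g(r)=\lim\theta(t-r,t)$. By the curvature bound,
\begin{equation}\label{eq:zero}
g(r)=\det D\cdot r^{n-1}(1+O(r))\qquad\text{as }r\to0 .
\end{equation}

Let $\mathcal Z\subset\mathcal E$ be the closure of the set of functions $z\det(\id-B\,\Gamma(\cdot)^{-1})$, with $z\in\R$ and $B$ real symmetric. This closed semialgebraic set contains every $f_t$. It is a finite union of sets defined by finitely many polynomial inequalities $P_i\ge0$ \cite[Theorem 2.7.2]{BCR}.

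Each $P_i(g_t)$ is an exponential polynomial in $t$ that differs from $P_i(f_t)$ by $O(e^{-\infty t})$. Consider those that do not vanish identically. By looking at their product, we find arbitrarily large $t$ at which they all exceed $e^{-Ct}$ in modulus. Near such a $t$ they have the same signs as the $P_i(f_t)$. So $g_t\in\mathcal Z$ for all $t$ in some open interval.

Fix such a $t$, and write $g_t=\lim z_k\det(\id-B_k\Gamma(\cdot)^{-1})$. The convergence holds in a complex neighbourhood of $t$. By \eqref{eq:zero} and Hurwitz's theorem, $n-1$ zeros of $\det(\Gamma(\cdot)-B_k)$ converge to $t$. We now use $\Gamma'<0$ three times. The zeros are real, because $\Im\Gamma$ is definite at nonreal points near $t$. Each multiplicity equals the dimension of the kernel. And each eigenvalue of $\Gamma(\cdot)-B_k$ vanishes at most once.

So all $n-1$ eigenvalues vanish at points converging to $t$, which forces $B_k\to\Gamma(t)$. Thus $g_t$ is a multiple of $f_t$, and \eqref{eq:zero} gives $g_t=f_t$. By analyticity this holds for every $t$.
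\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Let $B$ be a coordinate ball of regular points. The vectors whose geodesics have both endpoints in $B$ form a nonempty open subset of $SX$. By Proposition \ref{prop:indep}, Proposition \ref{prop:exact} applies to a dense set of them. Since $X$ is analytic and $SX$ is connected, the function $v\mapsto\det A_v(r)$ is invariant under the geodesic flow on all of $SX$, for every $r$.

By Lemma \ref{lem:reg} this function is uniformly continuous. By \eqref{eq:contr}, vectors on the same strong stable manifold converge to each other under the flow. So $\det A_v(r)$ depends only on the forward endpoint of $c_v$. It is unchanged when the geodesic is reversed, since the volume density between two points is symmetric. Any two distinct boundary points are joined by a geodesic. Hence $\det A_v(r)$ does not depend on $v$, and $X$ is harmonic. \qed

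\end{document}
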